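\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{alemma}{Lemma A}
\newtheorem*{blemma}{Lemma B}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}
\newcommand{\HH}{{\rm HH}}
\newcommand{\HHD}{\HH^{\bullet}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ot}{\otimes}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
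\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}

\title[Products and brackets in the McKay correspondence]
{Cup products and Gerstenhaber brackets in the McKay correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite subgroup of $\SL(V)$ determines a skew group algebra and a quotient
singularity. We compare the Hochschild cohomology of the algebra with that of a
projective crepant resolution of the singularity. When $\dim V\leq 5$, the two
are isomorphic as Gerstenhaber algebras, and indeed as Batalin--Vilkovisky
algebras, for every group and every resolution. In arbitrary dimension, the
subalgebras generated by the twisted classes of degree two are isomorphic. We do
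not assume the derived McKay conjecture. In place of a derived equivalence, we
construct a kernel which is not required to be invertible but which deforms
along with both sides.
\end{abstract}

\section{Introduction}

Let $G$ be a finite subgroup of $\SL(V)$, where $V$ is a complex vector space of
dimension $n$. The variety $X=\Spec S(V)^G$ may have smooth models of two kinds.
One is the skew group algebra $A=S(V)\#G$. The other is a crepant resolution
$Y\to X$, which exists only for special groups and is rarely unique. The
Hochschild cohomology of $A$ is known in detail. Farinati~\cite{Fa} and Ginzburg
and Kaledin~\cite{GK} found the underlying vector space. The chain maps of
Shepler and Witherspoon~\cite{SW1} were built to compute the cup product and the
Gerstenhaber bracket, and these operations were determined in
\cite{HT,SW2,SW3,NW}. Part of the motivation in~\cite{SW1} is the expectation
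that the answers also describe $Y$.

That expectation would follow from the derived McKay conjecture, which asks for
an equivalence between the derived categories of $A$ and $Y$ (see
Reid~\cite{Re} and Keller~\cite{Ke}). The conjecture holds for $n\leq 3$
\cite{KV,BKR,Br}, for abelian groups~\cite{Ka}, for symplectic
groups~\cite{BK}, and for $G$-Hilbert schemes with small fibers~\cite{BKR}. For
an arbitrary group and resolution in dimension at least four, the results we
know in the literature are additive. Batyrev~\cite{Ba}, Denef and
Loeser~\cite{DL}, and Yasuda~\cite{Ya} computed Betti and Hodge numbers by
motivic integration, which does not keep track of products.

In this paper, we prove the multiplicative statement in the first two dimensions
beyond the range of Bridgeland, King, and Reid. \emph{If $n\leq 5$, then for
every $G$ and every projective crepant resolution $Y$ there is an isomorphism
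\[
\HHD(S(V)\#G)\ \cong\ \HHD(Y)
\]
over $S(V)^G$ preserving the cup product, the Gerstenhaber bracket, and the
Batalin--Vilkovisky operator} (Theorem~\ref{main}). For all $n$, we prove that
the subalgebra of $\HHD(Y)$ generated by the Kodaira--Spencer classes $H^1(Y,T_Y)$
is isomorphic to the subalgebra of $\HHD(A)$ generated by the twisted classes of
degree two (Theorem~\ref{yukawa}). We do not obtain the whole ring for $n\geq6$,
and we do not prove a derived equivalence.

The method rests on one observation. A Fourier--Mukai kernel respects
multiplication by a class of degree two as soon as it lifts to the corresponding
deformation. It need not be invertible. An equivalence between $A$ and $Y$ is
available away from codimension four, and it is enough to deform both algebras
compatibly. Taking a closure in the total space of the family then produces a
kernel which deforms over all of $X$. Specializing a correspondence from a
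deformation goes back to Huybrechts~\cite{Hu}. Ginzburg and Kaledin~\cite{GK}
used deformations to find the singular cohomology ring of a symplectic
resolution. In those arguments the general fiber is understood completely. Here
it may remain singular, and we use nothing about its singularities.

In Section~\ref{prelim}, we fix notation, describe $Y$ along the strata of $X$,
and state an additive comparison which serves as a tool. We construct the
deforming kernel in Section~\ref{kernel}. In Section~\ref{relations}, we use it to
match the relations among products on the two sides. In Section~\ref{iso}, we
correct it one stratum at a time to obtain the isomorphism. The additive
comparison is proved in the appendix.

We work over $\CC$, and crepant resolutions are always projective.

\section{Preliminary material}\label{prelim}

Let $M=V^*$, so that $X=M/G$. Let $\cX=[M/G]$, whose coherent sheaves are the
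finitely generated $A$-modules, and fix a crepant resolution $\pi:Y\to X$. If $H$
is the stabilizer of a point of $M$, the {\bf stratum} of $H$ is the image in $X$
of the points with stabilizer exactly $H$. Let $X_j$ be the open union of the
strata of codimension at most $j$, and let $Y_j=\pi^{-1}(X_j)$.

A constant volume form on $M$ gives volume classes for $A$ and for $Y$. Cap
product with them identifies $\HH^i$ with $\HH_{n-i}$, and Connes' differential
becomes the Batalin--Vilkovisky operator $\Delta$. The bracket $[x,y]$ is, up to
sign, $\Delta(xy)-\Delta(x)y-(-1)^{|x|}x\Delta(y)$ (see~\cite{Gi}). Thus a ring
isomorphism commuting with $\Delta$ preserves brackets.

\subsection*{Hochschild cohomology of $S(V)\#G$}
Give $V$ {\bf weight} one. By \cite{Fa,GK}, there is an isomorphism of
$S(V)^G$-modules
\begin{equation}\label{sectors}
\HH^i(A)\ \cong\ \Bigl(\bigoplus_{g\in G}\Omega^{n-i}(M^g)\Bigr)^G ,
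\end{equation}
under which a form of weight $w$ has weight $w-n$ on the left. We call the
weight $-i$ part $C^i$ of $\HH^i$ the space of {\bf constant classes}. The
following facts are read off from~(\ref{sectors}).
\begin{itemize}
\item[(P1)] The weight spaces are finite dimensional, and $\HH^i$ has no weight
below $-i$. Moreover $C^0=\CC$ and $C^1\cong M^G$.
\item[(P2)] The support of a nonzero element of $\HH^i$ has codimension at most
$i$ in $X$.
\item[(P3)] If $M^G=0$, the submodule $\Sigma$ of classes supported at the origin
lies in $C^n$.
\end{itemize}
The {\bf twisted classes} of degree two form the torsion submodule of $\HH^2$.
Let $\Xi$ be the space of constant twisted classes. Then $C^2(A)=\Pi\oplus\Xi(A)$,
where $\Pi=(\Wedge^2M)^G$.

\subsection*{Correspondences}
For a quasi-projective variety $B$, let $\cK(B)$ be the following additive
category. Its objects are the smooth Deligne--Mumford quotient stacks equipped
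with a proper map to $B$. A {\bf correspondence} from $\cW_1$ to $\cW_2$ is an
element of $G_0(\cW_1\times_B\cW_2)\ot\CC$. We compose correspondences by
convolution, viewing them as complexes on $\cW_1\times\cW_2$ with supports. A
proper map $B'\to B$ gives a functor $\cK(B')\to\cK(B)$.

Hochschild homology is an additive invariant (see~\cite{TV}), so a correspondence
induces a map on it. This map is functorial, is $\cO_B$-linear, commutes with
Connes' differential, and is compatible with \'etale base change and exterior
products. A correspondence $\gamma$ between $\cX$ and $Y$, in either direction,
thus induces a map $\gamma_*$ on $\HHD$ commuting with $\Delta$. Scaling acts on
$Y$ by Lemma~\ref{monomial} below. Since $\gamma$ lifts to $\Gm$-equivariant
$G$-theory, $\gamma_*$ preserves weights.

\subsection*{Slices}
We need a form of the theorem of Ito and Reid~\cite{IR} on crepant divisors. For
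the next lemma only, let $M$ be any smooth quasi-projective $G$-variety. Call $M$
{\bf admissible} if $G$ acts freely on a dense open set and stabilizers act on
tangent spaces with determinant one.

Suppose $g$ has order $r$ and fixes $x$. Choose coordinates $x_i$ at $x$ with
${}^gx_i=e^{2\pi\sqrt{-1}a_i/r}x_i$ and $0\leq a_i<r$. Assigning $a_i$ to $x_i$
defines the {\bf $g$-order} of a function at $x$. It does not depend on the
coordinates, since an eigenfunction with exponent $a$ has $g$-order at least $a$.
The pair $(g,x)$ is {\bf junior} if $\sum a_i=r$. Given a $G$-invariant, locally
constant function $c$ from such fixed pairs to the natural numbers, let
$J(c)\subset\cO_{M/G}$ be the ideal of functions having $g$-order at least
$c(g,x)$ at $x$ for all $(g,x)$.

\begin{lemma}\label{monomial}
Let $M$ be admissible. Every normal variety $Z$ with a crepant projective
birational map $f:Z\to M/G$ is the blow-up of some $J(c)$, with $c$ supported on
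junior pairs.
\end{lemma}

\begin{proof}
As $M/G$ is $\mathbb Q$-factorial, some $f$-very ample divisor has the form $-E$
with $E$ exceptional. Then $Z$ is the blow-up of $f_*\cO(-E)$, an ideal defined by
lower bounds on the valuations of the exceptional prime divisors. Let $D$ be a
prime divisor above one of these, on the normalization of $Z$ in the function
field of $M$. Its inertia group is generated by an element $g$ of some order $r$,
acting on a uniformizer by $e^{2\pi\sqrt{-1}/r}$. By crepancy, a local volume form
of $M$ vanishes to order $r-1$ along $D$. Since $D$ is exceptional over the smooth
variety $M$, we have $r>1$. Take coordinates as above at a point of the center of
$D$. Then $\ord_Dx_i\equiv a_i$ modulo $r$, so
\[
r-1=\ord_D(dx_1\wedge\cdots\wedge dx_n)\geq\sum\ord_Dx_i-1\geq\sum a_i-1\geq r-1 .
\]
Hence the pair is junior, $\ord_Dx_i=a_i$, and $\bigwedge_i dx_i/x_i$ has nonzero
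residue along $D$. The last fact implies that the leading terms of the $x_i$ along
$D$ are algebraically independent. So $\ord_D$ is the $g$-order along a component
of $M^g$.
\end{proof}

We return to $M=V^*$. Let $H$ be a stabilizer with normalizer $N$. Write
$M=M_H\times M^H$, where $M_H$ is the $H$-stable complement. Let $X_H=M_H/H$, and
let $A_H$ be the corresponding skew group algebra. The points of $M$ whose
stabilizer lies in $H$ have as quotient by $H$ an open set
$U\subset X_H\times M^H$, and $U\to X$ is \'etale. Write $Y$ as the blow-up of
$J(c)$, and let $Y_H$ be the blow-up of $X_H$ defined by $c|_H$. Then
\[
\cX\times_XU=([M_H/H]\times M^H)|_U
\quad\text{and}\quad
Y\times_XU=(Y_H\times M^H)|_U .
\]
So $Y_H\to X_H$ is a crepant resolution near the origin, and hence everywhere by
scaling. We call $(A_H,Y_H)$ the {\bf slice} at $H$.

Pull a correspondence $\gamma$ back to $U$ and extend it over $X_H\times M^H$. By
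homotopy invariance of $G_0$,
\begin{equation}\label{slice}
\gamma|_U=(\gamma_H\boxtimes\id)|_U
\end{equation}
for some correspondence $\gamma_H$ on the slice. Over $U$, cohomology is the
tensor product of the cohomology of the slice with the polyvector fields on
$M^H$, and $\gamma_*$ is $(\gamma_H)_*\ot1$. In particular, $(\gamma_H)_*$ is
determined by $\gamma$ and is $N$-equivariant.

\subsection*{The additive comparison}
The next statement refines the numerical results of \cite{Ba,DL,Ya}. We need it
relative to $X$, and so we include a proof in the appendix.

\begin{thm}\label{additive}
The objects $\cX$ and $Y$ of $\cK(X)$ are isomorphic.
\end{thm}

\begin{cor}\label{transport}
Properties {\rm(P1)--(P3)} hold for $\HHD(Y)$, and its weight spaces have the same
dimensions as those of $\HHD(A)$. For each slice, of dimension $m$ say, the
following hold.
\begin{enumerate}
\item $\Sigma(A_H)\cong\Sigma(Y_H)$ as $N$-modules.
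\item Every linear map $C^m(A_H)\to\Sigma(Y_H)$, extended by zero to the other
degrees and weights, is induced by a correspondence supported over the origin.
\end{enumerate}
\end{cor}

\begin{proof}
Everything but (2) follows by applying the isomorphism and its slices. The space
$C^m(A_H)$ is $\HH_0(\CC H)$, so traces on the simple modules at the origin span
its dual. The Chern character of such a module, with character $\chi$, has
$g$-component a nonzero multiple of $\chi(g^{\pm1})\det(1-g|_{M_H})$. These classes
therefore span $\Sigma(A_H)$. By Theorem~\ref{additive}, Chern characters of
sheaves on the central fiber of $Y_H$ span $\Sigma(Y_H)$. Exterior products of the
two kinds of sheaves give (2).
\end{proof}

\section{A correspondence which deforms}\label{kernel}

In this section, $n$ is arbitrary. Let $Q$ be the part of the $G$-Hilbert scheme
lying over $X_3$, and let $\cP$ be its tautological bundle of $A$-modules. Applying
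\cite[Theorem 1.2]{BKR} to slices, we see that $Q\to X_3$ is a crepant resolution
and that $\cP$ is the kernel of an equivalence with $\cX|_{X_3}$. Over $X_2$ the
slices are surfaces, so $Q$ and $Y$ coincide there. The equivalence thus gives a
canonical ring isomorphism $\theta$ from $\HHD(A)$ to $\HHD(Y)$ over $X_2$. It is
compatible with passage to slices and with products of groups.

\begin{prop}\label{tilting}
There are isomorphic open sets $Y^\flat\subset Y_3$ and $Q^\flat\subset Q$,
containing the preimages of $X_2$, whose complements have fibers of dimension at
most one over $X$. There is a perfect complex $\cT$ on $Y_3$ which restricts to
$\cP$ on $Y^\flat$ and satisfies
\[
\End(\cT)=A,\qquad \Ext^i(\cT,\cT)=0\quad\text{for } i<0\text{ and }i=1,2 .
\]
\end{prop}

\begin{proof}
By \cite[Corollary 1.1.3]{BCHM}, the varieties $Q$ and $Y_3$ are connected by flops
$Y'\to Z\leftarrow Y''$ over $X_3$. By Lemma~\ref{monomial}, each such diagram is
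\'etale locally on $X_3$ either trivial or the product of a threefold flop with an
affine space. Threefold flops preserve smoothness~\cite{Ko}, and the structure
sheaf of $Y'\times_ZY''$ is the kernel of an equivalence \cite{Br,Ch,VdB}. Both
properties are local on $X_3$, so they hold for our flops.

Let $Y^\flat\cong Q^\flat$ be the locus untouched by all the flops, and let $\cT$ be
the image of $\cP$ under the composite equivalence. Then
$\Ext^i(\cT,\cT)=H^i(X_3,A)$. The claim follows because $A$ is a maximal
Cohen--Macaulay module and $X\setminus X_3$ has codimension at least four.
\end{proof}

We recall why a functor which deforms respects a cap product.

\begin{lemma}\label{cap}
Suppose a dg functor $F:\mathcal C\to\mathcal C'$ lifts to flat deformations over
$\CC[\epsilon]/(\epsilon^2)$ with Hochschild classes $\xi$ and $\xi'$. Then
$F_*(\xi\cap u)=\xi'\cap F_*(u)$ for all $u$ in $\HH_\bullet(\mathcal C)$.
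\end{lemma}

\begin{proof}
The $\epsilon$-term of the lift is a cochain whose coboundary is the difference of
the images of $\xi$ and $\xi'$ in the Hochschild complex of $\mathcal C$ with
coefficients in $\mathcal C'$. Each side of the equation is obtained by capping $u$
with this common class and applying
$\HH_\bullet(\mathcal C,\mathcal C')\to\HH_\bullet(\mathcal C')$.
\end{proof}

\begin{thm}\label{deforming}
There are correspondences $\gamma:\cX\to Y$ and $\gamma':Y\to\cX$ whose induced
maps $\Phi$ and $\Phi'$ have the following properties.
\begin{enumerate}
\item They are invertible over $X_3$, and equal $\theta$ and $\theta^{-1}$ over
$X_2$.
\item They preserve $1$, are bijective in degrees at most three, and are mutually
inverse in degrees at most two.
\item $\Phi(\xi x)=\Phi(\xi)\Phi(x)$ and $\Phi'(\eta y)=\Phi'(\eta)\Phi'(y)$ for all
$\xi\in\Xi(A)$, $\eta\in\Xi(Y)$, $x\in\HHD(A)$, and $y\in\HHD(Y)$.
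\end{enumerate}
\end{thm}

\begin{proof}
{\bf Step 1: Deforming $Y$.} As $X$ has rational singularities,
$H^i(Y,\cO_Y)=0$ for $i>0$. The Hochschild--Kostant--Rosenberg decomposition gives
$\HH^2(Y)=H^0(Y,\Wedge^2T_Y)\oplus H^1(Y,T_Y)$, and the second summand is the torsion
submodule. So $\Xi(Y)$ is the weight $-2$ part of $H^1(Y,T_Y)$.

Let $R$ be the completed symmetric algebra of $\Xi(Y)^*$, with maximal ideal $\m$.
The tautological deformation of $Y$ over $R/\m^2$ is $\Gm$-equivariant. The
obstruction to extending it equivariantly from $R/\m^j$ to $R/\m^{j+1}$ lies in a
sum of copies of the weight $-2j$ part of $H^2(Y,T_Y)\subset\HH^3(Y)$. This space is
zero for $j\geq2$ by (P1). We obtain a formal deformation $\widehat Y$ over $R$.

Functions and an ample line bundle lift to $\widehat Y$. Its ring of functions
$\widehat O$ is therefore an $\m$-adically complete noetherian domain, flat over $R$,
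with $\widehat O/\m\widehat O=S(V)^G$. By Grothendieck's existence theorem,
$\widehat Y$ is the completion of a projective $\widehat O$-scheme $\cY$. This scheme
is regular, integral, and flat over $R$.

{\bf Step 2: Deforming $A$.} The obstructions to lifting $\cT$ lie in
$\Ext^2(\cT,\cT)=0$ (see~\cite{HuT}). So $\cT$ lifts to a compatible system
$\widehat\cT$ on the part of $\widehat Y$ over $X_3$. Since $\Ext^{-1}$ and $\Ext^1$
vanish, the limit $\widehat A$ of the endomorphism rings is flat over $R$, with
$\widehat A/\m\widehat A=A$. It is a finite $\widehat O$-algebra. The inclusion of the
separable algebra $\CC G$ into $A$ lifts to $\widehat A$. Let $e\in\CC G$ be the
averaging idempotent.

Let $\cQ$ be the projective $\widehat O$-scheme of locally free $\widehat A$-module
quotients of $\widehat Ae$ whose fibers are the regular representation. Let
$\mathcal U$ be its universal bundle. The special fiber of $\cQ$ is the $G$-Hilbert
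scheme.

Over $Y^\flat$, the system $\widehat\cT$ is a vector bundle and $e\widehat\cT$ is a
line bundle. The map $\widehat Ae\ot_{\widehat O}e\widehat\cT\to\widehat\cT$ is
surjective there, since it is so modulo $\m$. It defines a morphism from the formal
neighborhood of $Y^\flat$ in $\cY$ to that of $Q^\flat$ in $\cQ$. This morphism is an
isomorphism modulo $\m$ and has flat source, so it is an isomorphism.

{\bf Step 3: The kernels.} Both $\cY$ and $\cQ$ map isomorphically to
$\Spec\widehat O$ over an open set containing the smooth locus of $X$. Let $\Gamma$ be
the closure of this open set in $\cY\times_{\widehat O}\cQ$, with projections $p$ and
$q$.

At a closed point $y$ of $Y^\flat$, Step 2 gives a morphism
$\Spec\widehat\cO_{\cY,y}\to\cQ$ over $\widehat O$. Scheme-theoretic closure commutes
with flat base change, and $\widehat\cO_{\cY,y}$ is a domain. Hence the base change of
$\Gamma$ to this ring is the graph of that morphism. Thus $p$ is an isomorphism near
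$Y^\flat$. By the same argument, $q$ is an isomorphism near $Q^\flat$. Set
\[
\cN=Rp_*q^*\mathcal U\qquad\text{and}\qquad\cN'=Rp_*q^*\mathcal U^\vee .
\]
These are bounded complexes of coherent sheaves on $\cY$, with a left and a right
action of $\widehat A$, respectively. As $R$ is regular, their derived restrictions
to $\m=0$ are bounded. Let $\gamma$ and $\gamma'$ be the classes of these
restrictions.

{\bf Step 4: Verification.} Let $\sigma:Q\to Y_3$ be the correspondence over $X_3$
given by $\cO_\Gamma\ot^L_R\CC$, and let $\sigma^t$ be its transpose. Over $X_3$ we
have $\gamma=\sigma\circ[\cP]$ and $\gamma'=[\cP]^{-1}\circ\sigma^t$.

By Step 3, $\sigma$ is the graph of $Q^\flat\cong Y^\flat$ wherever either coordinate
lies in these sets. Hence $\sigma^t\sigma-\id$ is supported on the fiber square of
$Q\setminus Q^\flat$, which has dimension at most $(n-3)+2=n-1$. By Riemann--Roch
\cite[Chapter 18]{Fu}, correspondences of dimensions at most $a$ and $b$ between
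smooth $n$-folds compose to one of dimension at most $a+b-n$. So
$\sigma^t\sigma-\id$ is nilpotent. The same holds for $\sigma\sigma^t-\id$. This
proves (1).

By (1) and (P2), the maps are injective in degrees at most three, preserve $1$, and
are mutually inverse in degrees at most two. Corollary~\ref{transport} then gives
(2).

Finally, an element $\eta$ of $\Xi(Y)$ is a map $R\to\CC[\epsilon]/(\epsilon^2)$. Base
change along it gives first order deformations $Y_\epsilon$ and $A_\epsilon$. The
Hochschild class of $Y_\epsilon$ is $\eta$ (see~\cite{To}). Let $\xi$ be that of
$A_\epsilon$. The derived base changes of $\cN$ and $\cN'$ define functors between the
perfect complexes over $A_\epsilon$ and $Y_\epsilon$, lifting the functors which induce
$\Phi$ and $\Phi'$. By Lemma~\ref{cap},
\[
\Phi(\xi x)=\eta\,\Phi(x)\qquad\text{and}\qquad\Phi'(\eta y)=\xi\,\Phi'(y).
\]
Taking $x=1$ and $y=1$ gives $\Phi(\xi)=\eta$ and $\Phi'(\eta)=\xi$. By (2), $\xi$ runs
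through $\Xi(A)$ as $\eta$ runs through $\Xi(Y)$. This proves (3).
\end{proof}

By (P2), the restriction of $\Phi$ to degrees at most two is the unique extension of
$\theta$. We denote it by $\theta$ as well. It is compatible with slices.

\section{Relations among products}\label{relations}

We now compare the relations satisfied by products on the two sides, first for
twisted classes in any dimension and then for constant classes in dimensions four
and five.

\begin{thm}\label{yukawa}
For every $n$, the map $\theta$ extends to an isomorphism from the
$S(V)^G$-subalgebra of $\HHD(A)$ generated by the twisted classes of degree two onto
the $S(V)^G$-subalgebra of $\HHD(Y)$ generated by $H^1(Y,T_Y)$.
\end{thm}

\begin{proof}
Let $L$ be the module of twisted classes of degree two, identified on the two sides
by $\theta$. We must show, for each $k\geq 1$, that the maps from $\Sym^k_{S(V)^G}L$ to
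$\HH^{2k}(A)$ and to $\HH^{2k}(Y)$ have the same kernel. We induct on $n$. Along each
stratum, $L$ is obtained from the twisted classes of the slice by extension of
scalars. So we may assume that $M^G=0$ and that the kernels agree away from the
origin.

Let $u$ be a homogeneous element of either kernel. Its image on the other side is
supported at the origin. By (P3), that image vanishes unless $u$ has weight $-2k$. In
that case (P1) shows that $u$ is a polynomial in elements of $\Xi$. By
Theorem~\ref{deforming}(3), the maps $\Phi$ and $\Phi'$ exchange the two values of
such a polynomial. Hence both values are zero.
\end{proof}

To go further, we must account for invariant bivectors. They occur only in two
situations.

\begin{lemma}\label{bivectors}
Suppose that $n$ is $4$ or $5$, that $M^G=0$, and that $\Pi\neq0$. Then one of the
following holds.
\begin{enumerate}
\item $n=4$ and $\Pi$ is spanned by a nondegenerate bivector.
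\item $M=M'\times M''$, $G=G'\times G''$, and $Y=Y'\times Y''$, where $\dim M'=2$ and
$Y'$, $Y''$ are crepant resolutions of the factors.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n=5$, an invariant bivector of rank four would give an invariant vector. If $n=4$
and $\dim\Pi\geq2$, the Pfaffian has a nontrivial zero on $\Pi$. So outside case (1),
some invariant bivector has rank two. Then $G\subset\SL(M')\times\SL(M'')$ with
$\dim M'=2$, and every junior element lies in one factor.

A group admitting a crepant resolution is generated by its junior elements
(Yamagishi~\cite{Yam}), so $G=G'\times G''$. The ideal $J(c)$ of Lemma~\ref{monomial}
is then the exterior product of ideals on the two factors, and its blow-up is the
product of their blow-ups.
\end{proof}

\begin{prop}\label{matching}
Suppose that $M^G=0$, and that either $n=4$, or $n=5$ and $\Pi=0$. Then $\Phi\ot\Phi$
carries the kernel of the multiplication $C^2\ot C^{n-2}\to C^n$ for $A$ onto the
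corresponding kernel for $Y$.
\end{prop}

\begin{proof}
Consider first the kernels of $\Xi\ot C^{n-2}\to C^n$. By Theorem~\ref{deforming},
$\Phi\ot\Phi$ maps the one for $A$ injectively into the one for $Y$, and
$\Phi'\ot\Phi'$ does the reverse. These spaces are finite dimensional, so the maps
are bijective. This settles the case $\Pi=0$.

Now let $n=4$ and $\Pi\neq0$. The statement involves only $\theta$. In case (2) of
Lemma~\ref{bivectors}, $\theta$ is the restriction of the tensor product of the ring
isomorphisms for two surfaces, and the claim is clear.

In case (1), let $\beta$ span $\Pi$. Modulo commutativity, an element of $C^2\ot C^2$
has the form $a\,\beta\ot\beta+\beta\ot\xi+u$, with $\xi\in\Xi$ and $u\in\Xi\ot\Xi$.
Suppose its product vanishes over $X_2$. Restricting to the smooth locus gives $a=0$.
Along a stratum of codimension two, the product of $u$ is zero, since a surface slice
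has no $\HH^4$. There $\beta\xi$ is the tensor product of $\xi$ with the nonzero
component of $\beta$ tangent to the stratum. So $\xi=0$ by (P2). Since $\theta$ is a
ring isomorphism over $X_2$, this applies to relations on either side. All of them
thus come from commutativity and from $\Xi\ot\Xi$, which we have already treated.
\end{proof}

\section{The isomorphism of Gerstenhaber algebras}\label{iso}

The map $\Phi$ need not be multiplicative or invertible along the strata of
codimension four and five. We repair both defects by adding correspondences supported
on those strata.

\begin{thm}\label{main}
Let $G\subset\SL(V)$ be finite with $\dim V\leq5$, and let $Y$ be a projective crepant
resolution of $\Spec S(V)^G$. There is a correspondence $\gamma:\cX\to Y$ such that
\[
\gamma_*:\HHD(S(V)\#G)\longrightarrow\HHD(Y)
\]
is an isomorphism of Batalin--Vilkovisky algebras over $S(V)^G$. In particular, it
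preserves cup products and Gerstenhaber brackets.
\end{thm}

\begin{proof}
We induct on $n$. If $n=5$, $M^G=0$, and $\Pi\neq0$, then $Y$ is a product by
Lemma~\ref{bivectors}. We take the exterior product of the correspondences for the
factors. In all other cases, we start with the correspondence $\gamma$ of
Theorem~\ref{deforming}.

Call the stratum of $H$ {\bf good} if the map $\phi=(\gamma_H)_*$ of~(\ref{slice}) is
multiplicative and injective. We make the strata good in order of increasing
codimension, without changing $\gamma_*$ in degrees at most three. Let the stratum of
$H$ have codimension $m$, and suppose that all strata of smaller codimension are good.

Then $\phi$ is multiplicative and injective away from the origin of $X_H$. So its
kernel lies in $\Sigma(A_H)$, and
\[
D(x,y)=\phi(xy)-\phi(x)\phi(y)
\]
lies in $\Sigma(Y_H)\subset C^m(Y_H)$. By (P1), for homogeneous $x$ and $y$ the class
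$D(x,y)$ vanishes unless $x\in C^i$ and $y\in C^j$ with $i+j=m$. It also vanishes if $i$
or $j$ is at most one, because $\phi(1)=1$ and $C^1(A_H)=0$. If $m\leq3$, the stratum is
therefore good, since $\gamma_*$ is invertible over $X_3$.

Let $m$ be $4$ or $5$. By graded commutativity, only the pair $(i,j)=(2,m-2)$ remains.
In these degrees $\phi$ agrees with the map $\Phi$ for the slice. Indeed, for $m=4$ both
are $\theta$, and for $m=5$ the slice is all of $M$. Let $I\subset C^m(A_H)$ be the span
of the products $xy$ with $x\in C^2$ and $y\in C^{m-2}$. By Proposition~\ref{matching},
the rule
\[
\rho(xy)=\phi(x)\phi(y)
\]
defines an injective linear map $\rho:I\to C^m(Y_H)$. It is $N$-equivariant and agrees
with $\phi$ modulo $\Sigma(Y_H)$. In particular, it embeds $I\cap\Sigma(A_H)$ in
$\Sigma(Y_H)$.

By Corollary~\ref{transport}(1) and complete reducibility, this embedding extends to an
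$N$-isomorphism $\Sigma(A_H)\to\Sigma(Y_H)$. We have now defined $\rho$ on
$I+\Sigma(A_H)$. Extend $\rho-\phi$ to an $N$-linear map
\[
\lambda:C^m(A_H)\longrightarrow\Sigma(Y_H).
\]
By Corollary~\ref{transport}(2), $\lambda$ is induced by a correspondence $\delta$
supported over the origin of $X_H$. The map $\phi+\lambda$ agrees with $\phi$ away from
the origin. It is injective on $\Sigma(A_H)$ and multiplicative on $C^2\ot C^{m-2}$. By
the argument above, it is injective and multiplicative.

It remains to realize this change globally. The class $(\delta\boxtimes\id)|_U$ is
supported over $U\cap M^H$, which is the preimage in $U$ of the stratum and is a Galois
cover of it with group $N/H$. Push the class forward along this cover, divide by
$|N/H|$, and extend it to a correspondence supported over the closure of the stratum.
Its slice at $H$ is the average of the $N$-translates of $\delta$, and so induces
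$\lambda$. Add this correspondence to $\gamma$. The stratum becomes good, and no other
stratum of codimension at most $m$ is affected. By (P2), $\gamma_*$ is unchanged in
degrees at most three.

After finitely many steps every stratum is good, including that of $G$ itself. Thus
$\gamma_*$ is an injective ring homomorphism. It preserves weights, so it is bijective
by Corollary~\ref{transport}. Like any map induced by a correspondence, it is
$S(V)^G$-linear and commutes with $\Delta$.
\end{proof}

Calaque and Van den Bergh~\cite{CV} proved that the Hochschild cohomology of a smooth
variety is isomorphic, as a Gerstenhaber algebra, to the cohomology of its polyvector
fields. Hence we obtain the following.

\begin{cor}
For $\dim V\leq5$, the Gerstenhaber algebra $\bigoplus_{p,q}H^q(Y,\Wedge^pT_Y)$, with
the wedge product and Schouten bracket, does not depend on the projective crepant
resolution $Y$. It is isomorphic to $\HHD(S(V)\#G)$, so its operations are given by the
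formulas of \cite{SW2,NW}.
\end{cor}

\begin{remark}
The bound on the dimension enters because, for $n\leq5$, every nonzero product has a
factor of degree at most two. For $n=6$ one meets products of two classes of degree
three. These are not tangent to deformations over an ordinary base, and the closure
in Step 3 of Theorem~\ref{deforming} has no evident analog for them. One also meets
classes of degree four, on which we do not know $\Phi$ to be injective.
\end{remark}

\section*{Appendix: Proof of Theorem~\ref{additive}}

We blow up one stratum at a time and cancel the resulting summands. The first lemma
uses the cancellation argument of Evans~\cite{Ev}.

\begin{alemma}
Let $\cS=[\bar S/G]$, with $\bar S$ smooth and finite over $B$. In $\cK(B)$, if
$\cF^{\oplus d}\cong\cS^{\oplus d}$ with $d\geq1$, then $\cF\cong\cS$. If
$\cW\oplus\cS\cong\cW'\oplus\cS$, then $\cW\cong\cW'$.
\end{alemma}

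\begin{proof}
We first show that each finitely generated subalgebra $\Lambda$ of $E=\End(\cS)$ is
finite dimensional. For $Z\subset B$ closed, let $E_Z$ be the complexified $G_0$ of the
part of $\cS\times_B\cS$ over $Z$. It is a left $E$-module. We prove by noetherian
induction that $\Lambda x$ is finite dimensional for all $x$ in $E_Z$.

Let $b$ be a generic point of $Z$. Let $K$ be the sum of the images of the $E_{Z'}$, for
closed $Z'\subset Z$ not containing $b$. Then $E_Z/K$ is the complexified $G_0$ of the
fiber over $b$, which is finite dimensional. Choose a finite dimensional subspace $E'$
containing $x$ and mapping onto $E_Z/K$. The generators of $\Lambda$ carry $E'$ into
$E'+K'$ for some finite dimensional $K'\subset K$. Then $E'+\Lambda K'$ is
$\Lambda$-stable, and it is finite dimensional by induction. Now take $Z=B$ and $x=1$.

If $\cF^{\oplus d}\cong\cS^{\oplus d}$, then $\End(\cS\oplus\cF)$ is a corner of a matrix
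algebra over $E$. So the two projections and the entries of the isomorphism and its
inverse lie in a finite dimensional subalgebra. The Krull--Schmidt theorem for that
subalgebra gives $\cF\cong\cS$.

For the second claim, let $f$ be the isomorphism and $f'$ its inverse. In matrix
notation, $f_{\cS\cS}f'_{\cS\cS}+f_{\cS\cW}f'_{\cW\cS}=1$ in $E$. Finite dimensional
algebras have stable range one, so $f_{\cS\cS}+f_{\cS\cW}f'_{\cW\cS}\,z$ is invertible
for some $z$ in $E$. Thus a column operation makes the entry $f_{\cS\cS}$ invertible, and
Gaussian elimination gives $\cW\cong\cW'$.
\end{proof}

The second lemma is a $K$-theoretic form of the window theorem of
Halpern-Leistner~\cite{HL} and Ballard, Favero, and Katzarkov~\cite{BFK}. Let $L$ be a
reductive group. Let $L\times\Gm$ act on a smooth quasi-projective variety $P$ with an
invariant map to $B$. Assume that $P$ is equivariantly projective over a variety which
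is affine over a variety with trivial $\Gm$-action. Let $F$ be the fixed locus of $\Gm$,
and let $P^+$ and $P^-$ be the sets of points having a limit at $0$ and at $\infty$.
Define contravariant functors on $\cK(B)$ by
\[
h_P(\cW)=G_0(\cW\times_B[P/L\times\Gm])\ot\CC,\qquad
\bar h_F(\cW)=G_0(\cW\times_B[F/L])\ot\CC .
\]

\begin{blemma}
If the weights on the tangent space at each fixed point add up to $w\geq0$, then
$h_{P\setminus P^-}\cong h_{P\setminus P^+}\oplus\bar h_F^{\oplus w}$.
\end{blemma}

\begin{proof}
Suppose first that $P^\pm$ are smooth closed subvarieties, fibered over $F$ by the limit
maps as in~\cite{BB}. Write $i:F\to P$, $j:P^+\to P$, and $q:P^+\to F$. Filtering fiber
coordinates by weight shows that $q$ is an iterated torsor under equivariant vector
bundles. By homotopy invariance and localization~\cite{Th}, the cokernel of
\[
j_*q^*:\ \bar h_F[\tau^{\pm1}]=h_F\longrightarrow h_P
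\]
is $h_{P\setminus P^+}$. The composite $i^*j_*q^*$ is multiplication by
$\lambda_{-1}(N_-^\vee)$, where $N_-$ is the negative weight part of the normal bundle of
$F$. This is a polynomial in $\tau$ with constant term $1$ and invertible leading
coefficient. Its degree $\eta_-$ is minus the sum of the negative weights, a locally
constant function on $F$.

Let $W_\eta\subset h_P$ be the subfunctor of classes whose image under $i^*$ involves only
the powers $\tau^k$ with $0\leq k<\eta$. Division with remainder gives
$h_P=W_{\eta_-}\oplus j_*q^*h_F$. Hence $W_{\eta_-}\cong h_{P\setminus P^+}$. In the same
way $W_{\eta_+}\cong h_{P\setminus P^-}$, where $\eta_+=\eta_-+w$ is the sum of the positive
weights. Division with remainder also gives
\[
W_{\eta_+}=W_{\eta_-}\oplus\bigoplus_{0\leq k<w}j_*q^*(\tau^k\bar h_F).
\]
All of these operations act on the factor $P$, so they commute with correspondences in
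$\cW$. This proves the special case.

In general, let $\mu$ be the weight on $F$ of the dual of an equivariant relatively ample
bundle. Write $x_0$ and $x_\infty$ for the limits of a point $x$. Locally over the base,
$P$ is closed in the product of an affine space and a projective space with linear
actions. There $\mu(x_0)$ and $\mu(x_\infty)$ are the least and greatest weights of the
nonzero homogeneous coordinates of $x$. Hence the sets $\{x\in P^+:\mu(x_0)>a\}$ and
$\{x\in P^-:\mu(x_\infty)<a\}$ are closed for each real $a$. Let $P_a$ be the complement
of their union. For an integer $a$, the special case applies to $P_a$, with fixed locus
$\mu^{-1}(a)$, and it compares $P_{a+1/2}$ with $P_{a-1/2}$. We conclude because
$P_a=P\setminus P^+$ for $a\ll0$ and $P_a=P\setminus P^-$ for $a\gg0$.
\end{proof}

We now prove a statement suited to induction. \emph{Let $M$ be an admissible $G$-variety,
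possibly disconnected. Let a torus $T$ act on $M$, commuting with $G$, so that $M$ is a
$T$-torsor over a quasi-projective variety $\bar M$. For each crepant resolution $Y$ of
$M/G$, the objects $\cX=[M/G\times T]$ and $\cY=[Y/T]$ of $\cK(\bar M/G)$ are isomorphic.}
Here $T$ acts on $Y$ by Lemma~\ref{monomial}. Theorem~\ref{additive} is the case $T=1$.

We induct first on the largest order of a stabilizer in $G$, and then on the number of
components of the locus where that order is attained. If $G$ acts freely, then $Y=M/G$ and
there is nothing to prove. Otherwise the locus is smooth and closed, since near each of
its points it is the fixed locus of the stabilizer. Let $S$ be a $G$-orbit of its
components, of codimension $d$, with ideal $I$.

Let $\widetilde M=\Spec\bigoplus_{j\in\mathbb Z}I^jt^{-j}$ be the deformation to the normal
bundle $M_0=\{t=0\}$. The group $\Gm$ acts with fixed locus $S$, with weight $1$ on the
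fibers of $M_0\to S$ and weight $-1$ in the direction of $t$. Thus
$\widetilde M^+=M_0$ and $\widetilde M^-=S\times\mathbb A^1$.

Write $Y$ as the blow-up of $J(c)$. Pull $c$ back to $\widetilde M$, and let $\widetilde Y$
be the corresponding blow-up of $\widetilde M/G$. Over $t\neq0$ it is $Y\times\Gm$. At a
point $s$ of $S$, linearization gives a $G_s$-equivariant isomorphism
$\widehat\cO_{\widetilde M,s}\cong\widehat\cO_{M,s}[[t]]$. The ideal $J(c)$ depends only on
the action and on $c$. So formally over $s$, the map $\widetilde Y\to\widetilde M/G$ is the
product of $Y\to M/G$ with the $t$-line.

Every $\Gm$-orbit in $M_0$ has a point of $S$ in its closure. It follows that
$\widetilde M$ and $M_0$ are admissible, that $\widetilde Y$ is a crepant resolution of
$\widetilde M/G$, and that its fiber $Y_0$ at $t=0$ is a crepant resolution of $M_0/G$. Let
$F$ be the fixed locus of $\Gm$ in $\widetilde Y$, which lies in $Y_0$. By crepancy, the
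tangent weights along $F$ add up to $d-1$ on $\widetilde Y$ and to $d$ on $Y_0$.

Set $M'=\widetilde M\setminus(S\times\mathbb A^1)$ and $M''=M_0\setminus S$. They are torsors
under $T\times\Gm$, over the blow-up of $\bar M$ along $S/T$ and over its exceptional
divisor, respectively. A nonzero normal vector at $s$ is not fixed by all of $G_s$, so the
induction hypothesis applies to both. Let $\cX',\cY'$ and $\cX'',\cY''$ be the
corresponding stacks, formed using the restrictions of $\widetilde Y$ and $Y_0$. Pushing
forward to $B=\bar M/G$, we get $\cX'\cong\cY'$ and $\cX''\cong\cY''$ in $\cK(B)$.

Let $\cS=[S/G\times T]$ and $\cF=[F/T]$. Apply Lemma B to $\widetilde M$, $M_0$,
$\widetilde Y$, and $Y_0$. By Yoneda's lemma,
\[
\cX'\cong\cX\oplus\cS^{\oplus(d-1)},\quad \cX''\cong\cS^{\oplus d},\quad
\cY'\cong\cY\oplus\cF^{\oplus(d-1)},\quad \cY''\cong\cF^{\oplus d}.
\]
Lemma A gives first $\cF\cong\cS$ and then $\cY\cong\cX$. This completes the proof of
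Theorem~\ref{additive}.

\end{document}
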